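\documentclass[12pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sv}{\mathbf{S}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\mmse}{\mathrm{mmse}}

\title{On the Capacity Region of the Gaussian Interference Channel with Mixed Interference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the two-user Gaussian interference channel in which one receiver sees strong interference and the other sees weak interference. The sum capacity and the corner points of this channel are known, but its capacity region has remained open.

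We determine the entire capacity region for every pair of cross gains with $0<|a|<1\le |b|$ and $|ab|<1$, provided that the powers satisfy one explicit inequality. For fixed gains and a fixed power ratio, the inequality holds at all sufficiently high signal-to-noise ratios (SNRs). For $a^2=1/4$, $b^2=2$ and equal powers it holds from $14.2$~dB on. Gaussian superposition coding without time sharing achieves the region.

The converse rests on a reverse entropy inequality that holds in every dimension. It bounds the entropy gained by adding an \emph{arbitrary} independent signal to a random vector in terms of the entropy gained by adding Gaussian noise, and Gaussian vectors meet it with equality. Its proof uses an operator version of the single-crossing point property of the minimum mean square error (MMSE).
\end{abstract}

\section{Introduction}

Two transmitter--receiver pairs share the real channel
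\begin{subequations}\label{eq:channel}
\begin{align}
\Y_1&=\X_1+b\,\X_2+\Z_1,\\
\Y_2&=a\,\X_1+\X_2+\Z_2,
\end{align}
\end{subequations}
where all vectors lie in $\mathbb{R}^n$ and $\Z_1,\Z_2\sim\mathcal N(\mathbf 0,\mathbf I)$ are independent of the inputs. Transmitter $i$ encodes its own uniform message subject to $\E|\X_i|^2\le nP_i$, and the two messages are independent. The capacity region $\mathcal C$ is the closure of the set of rate pairs achievable with vanishing average error probability.

This Gaussian interference channel (G-IC) has three regimes.
\begin{enumerate}
\item \emph{Strong interference}, $|a|,|b|\ge1$. Both receivers can decode both messages, and $\mathcal C$ has been known since 1981 \cite{HK,Sato}.
\item \emph{Weak interference}, $|a|,|b|<1$. Treating interference as noise attains the sum capacity when the cross gains are small enough \cite{SKC,MK,AV}. The Han--Kobayashi (HK) scheme with Gaussian codebooks was recently shown to be suboptimal for one such channel \cite{Wyd}.
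\item \emph{Mixed interference}, $0<|a|<1\le|b|$. Receiver 1 can decode both messages, while receiver 2 has to tolerate part of $\X_1$. This is the regime studied here.
\end{enumerate}

Dytso, Bustin, Tuninetti, Devroye, Poor and Shamai \cite{Dytso}, following \cite{BS}, proposed to approach the G-IC by measuring the harm done by $\X_1$ through its MMSE at the unintended receiver. The solution of their max-I problem tells us how much rate user 1 can carry at a given MMSE. A capacity theorem also needs a bound in the other direction, on the rate that user 2 can carry next to a given $\X_1$. The difficulty is that user 2 may match a non-Gaussian codebook to the structure of the codebook of user 1. We isolate this difficulty as follows.

\begin{definition}[disturbed-rate problem]\label{def:problem}
For a random vector $\Sv$ with finite second moment and finite entropy, an independent $\Z\sim\mathcal N(\mathbf 0,\mathbf I)$ and $N>0$, put
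\begin{equation}
\Delta_N(\Sv):=\tfrac1n\big[h(\Sv+\sqrt N\Z)-h(\Sv)\big].
\end{equation}
Given upper bounds on $\Delta_N(\Sv)$ and on the power of $\X$, maximize
\[
I(\X;\X+\Sv+\sqrt N\Z)\qquad\text{or}\qquad I(\X;\X+\Sv)
\]
over independent $\Sv$ and $\X$.
\end{definition}

With $\Sv=\X_1+\Z_1$ and $N=a^{-2}-1$, the two objectives describe user 2 at receivers 2 and 1, respectively. By the I-MMSE relationship \cite{GSV},
\[
\Delta_N(\Sv)=\log\frac1{|a|}-\frac12\int_{a^2}^{1}\mmse(\X_1,\gamma)\,d\gamma ,
\]
where $\mmse(\X_1,\gamma)$ is the per-component MMSE of $\X_1$ at SNR $\gamma$. So the constraint in Definition~\ref{def:problem} concerns the area under the MMSE curve between the SNRs of the two receivers.

\subsection{Notation}
Logarithms are natural, and $\C(x):=\frac12\log(1+x)$. The letter $\Z$ always denotes a standard Gaussian vector independent of the signals. If $\U$ has a positive $C^1$ density $f_\U$, we write $V_\U:=-\log f_\U$ and call $\rho_\U:=\nabla V_\U(\U)$ its score.

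\subsection{On Normalization}
Entropies and inner products are taken per component:
\[
h_n(\U):=\tfrac1nh(\U),\qquad \langle\U,\U'\rangle:=\tfrac1n\E[\U^{\mathrm T}\U'],\qquad \|\U\|^2:=\langle\U,\U\rangle .
\]
The normalized Fisher information is $J(\U):=\|\rho_\U\|^2$.

\section{Past Work and Paper Contributions}

We use the following standard identities \cite{Stam,Blachman,GSV}.

\begin{prop}[score identities]\label{prop:score}
Let $\|\U\|<\infty$, $t>0$ and $\U_t=\U+\sqrt t\Z$. Then
\[
\E[\sqrt t\Z\,|\,\U_t]=t\rho_{\U_t},\qquad \tfrac{d}{dt}h_n(\U_t)=\tfrac12J(\U_t),\qquad J(\U_t)\le\tfrac1t .
\]
If $\U$ has a positive $C^1$ density and $J(\U)<\infty$, then $\E\rho_\U=\mathbf 0$ and $\langle\rho_\U,\U\rangle=1$. Moreover, $\rho_{\U+\U'}=\E[\rho_\U\,|\,\U+\U']$ for every $\U'$ independent of $\U$.
\end{prop}

We also use two regularity properties of Gaussian smoothing.

\begin{prop}[\cite{PW,GH}]\label{prop:smooth}
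With $\U_t$ as above, $|\nabla V_{\U_t}(u)|\le(3|u|+4\E|\U|)/t$ for all $u$. If $\U^k\to\U$ in law with bounded second moments, then $h(\U^k_t)\to h(\U_t)$.
\end{prop}

For mixed interference, the sum capacity was found in \cite{MK,WT}. The corner points are known through \cite{Costa85,PW,BPS}, and $\mathcal C$ is known to within half a bit per real channel use \cite{ETW}. The Gaussian HK region is studied in \cite{MK,ZZC}, and the outer bounds of \cite{GN} for the one-sided channel also apply. The preprint \cite{VP} announces capacity results for mixed channels based on a solution of the one-sided channel. Later work treats the one-sided problem as open \cite{GN,Liu}, and we do not use \cite{VP}. To our knowledge, the whole capacity region has not been established for any mixed channel.

If $\X$ is required to be white Gaussian with power at least $N$, the disturbed-rate problem is solved by Costa's concavity of entropy power \cite{CostaEPI}. That concavity is equivalent to the single-crossing point property (SCPP) of the MMSE \cite{GWSV,BPPS}. For arbitrary $\X$, the closest work concerns the first objective. Costa, Nair, Ng and Wang \cite{CNNW} conjectured Gaussian optimality for a Lagrangian form of it under covariance constraints. Liu \cite{Liu} disproved this at low power, proved local optimality in a stable regime, and proposed an amended conjecture for the range where power control is unnecessary. The second objective has a different structure. There $\X$ takes the place of the Gaussian noise and is not added to it, so neither of $\Sv+\X$ and $\Sv+\sqrt N\Z$ need be a degraded version of the other.

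\subsection{Contributions and Paper Outline}
Section~\ref{sec:main} states the main results.
\begin{itemize}
\item Theorem~\ref{thm:epi} solves the disturbed-rate problem in every dimension above explicit power thresholds.
\item Theorem~\ref{thm:cap} gives the capacity region of the mixed G-IC.
\end{itemize}
Section~\ref{sec:operator} develops the tools and proves Theorem~\ref{thm:epi}.
\begin{itemize}
\item Proposition~\ref{prop:spec} attaches to $\Sv$ a measure that plays the role of a Gaussian spectrum, and refines the SCPP.
\item Proposition~\ref{prop:max} gives the constraints that this measure obeys at a maximizer.
\item Proposition~\ref{prop:compare} uses those constraints to carry an upper bound along a path of Lagrange multipliers.
\end{itemize}
Section~\ref{sec:limits} discusses what remains open. The supporting proofs are in the appendices.

Three ingredients are borrowed. Projecting the score of a sum on its independent summands is the device of \cite{Stam,Blachman,JB}. The compactness argument for maximizers is modeled on \cite{GengNair}. Bounding a value function through a differential inequality in its parameters is an idea from the Hamilton--Jacobi approach to mean-field models \cite{Mourrat}.

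\section{Main Results}\label{sec:main}

\subsection{Disturbed-rate problem: Gaussian optimality}

\begin{theorem}\label{thm:epi}
Let $n\ge1$ and $N,s,p>0$. Let $\Sv,\X,\Z$ be independent, where $\Sv$ has finite second moment and finite entropy. Assume
\[
\Delta_N(\Sv)\le\C(N/s),\qquad \|\X\|^2\le p .
\]
\begin{enumerate}
\item[(a)] If $p\ge4(s+N)$, then
\begin{equation}\label{eq:back}
h_n(\Sv+\sqrt N\Z+\X)-h_n(\Sv+\sqrt N\Z)\le\C\Big(\frac p{s+N}\Big).
\end{equation}
\item[(b)] If $p\ge6s+7N$, then
\begin{equation}\label{eq:forw}
h_n(\Sv+\X)-h_n(\Sv)\le\C\Big(\frac ps\Big).
\end{equation}
\end{enumerate}
Both bounds are attained by $\Sv\sim\mathcal N(\mathbf 0,s\mathbf I)$ and $\X\sim\mathcal N(\mathbf 0,p\mathbf I)$.
\end{theorem}
\begin{IEEEproof}
See Section~\ref{sec:proof}.
\end{IEEEproof}

The bounds do not depend on the variance of $\Sv$. This matters because the total power of a superposition code can be far larger than the power of its private layer, which is what $s$ measures.

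\subsection{Mixed interference: the capacity region}

For $v\in[0,P_1]$, let $\R(v)$ be the set of nonnegative rate pairs with
\begin{subequations}\label{eq:region}
\begin{align}
R_1&\le\C(P_1),\label{eq:r1}\\
R_2&\le\C\Big(\frac{P_2}{1+a^2v}\Big),\label{eq:r2}\\
R_2&\le\C\Big(\frac{b^2P_2}{1+v}\Big),\label{eq:r3}\\
R_1+R_2&\le\C(v)+\C\Big(\frac{P_2+a^2(P_1-v)}{1+a^2v}\Big),\label{eq:r4}\\
R_1+R_2&\le\C(P_1+b^2P_2).\label{eq:r5}
\end{align}
\end{subequations}
Here $v$ is the private power of user 1. Put $\R:=\bigcup_{0\le v\le P_1}\R(v)$.

\begin{prop}[a special case of \cite{HK}]\label{prop:ach}
$\R\subseteq\mathcal C$.
\end{prop}
\begin{IEEEproof}
See Appendix~\ref{app:ach}.
\end{IEEEproof}

\begin{theorem}\label{thm:cap}
Let $0<|a|<1\le|b|$ and $|ab|<1$.
\begin{enumerate}
\item[(i)] If
\begin{equation}\label{eq:cond}
a^2b^2P_2\ \ge\ 7\,\min\Big\{1+a^2P_1,\ \frac{(1-a^2)(1+a^2P_1+P_2)}{1-a^2+(1-a^2b^2)P_2}\Big\},
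\end{equation}
then $\mathcal C=\R$.
\item[(ii)] If $a^2b^2P_2\ge14$, then for every $P_1$ the regions $\mathcal C$ and $\R$ coincide on the half-plane $R_2\ge\frac12\log15$. In particular, they coincide wherever $R_2$ is at least $2$ bits.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:conv}.
\end{IEEEproof}

For fixed gains, the right side of \eqref{eq:cond} is $O(1+P_1/P_2)$. The condition therefore holds eventually whenever $P_2\to\infty$ and $P_1=o(P_2^2)$, and in particular at high SNR for any fixed power ratio. For $a^2=1/4$, $b^2=2$ and $P_1=P_2=P$, it holds for all $P\ge26$.

Let $v_0:=(b^2-1)/(1-a^2b^2)$. When $0<v_0<P_1$, the sloped part of the boundary has three pieces:
\begin{itemize}
\item an arc with $v\le v_0$, on which receiver 2 limits $R_2$ through \eqref{eq:r2};
\item an arc with $v\ge v_0$, on which receiver 1 limits $R_2$ through \eqref{eq:r3};
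\item the sum-rate face \eqref{eq:r5}.
\end{itemize}
The second arc has no counterpart in the one-sided channel, and it is the reason why Theorem~\ref{thm:epi}(b) is needed.

If $|ab|\ge1$, then \eqref{eq:r2} implies \eqref{eq:r3} and the second arc disappears. The same converse, using only Theorem~\ref{thm:epi}(a), then gives $\mathcal C=\R$ when $P_2\ge4(1+a^2P_1)$.

\section{Properties of the MMSE Operator}\label{sec:operator}

By scaling we take $N=1$ throughout this section. We write $\W:=\Sv+\Z$ and $\Delta:=\Delta_1(\Sv)$. On square-integrable $\mathbb{R}^n$-valued functions of $\Sv$, define
\[
\A\varphi:=\E\big[\,\E[\varphi(\Sv)\,|\,\W]\ \big|\ \Sv\big].
\]
This is the operator behind maximal correlation. It is self-adjoint, $0\le\A\le1$, and $\langle\varphi,(1-\A)\varphi\rangle$ is the MMSE of estimating $\varphi(\Sv)$ from $\W$. Throughout, the variables $\theta\in(0,1)$ and $x\in(0,\infty)$ are linked by $\theta=1/(1+x)$.

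\begin{prop}[operator SCPP]\label{prop:spec}
Let $\Sv$ be centered, with finite second moment and a positive $C^1$ density such that $\nabla V_\Sv$ grows at most linearly. Put $g:=\Sv+\rho_\Sv$. Then
\begin{equation}\label{eq:cyclic}
\A g=\Sv,\qquad(1-\A)g=\rho_\Sv .
\end{equation}
There is a probability measure $m$ on $(0,\infty)$ such that, for every bounded Borel function $F$,
\begin{equation}\label{eq:spec}
\langle g,F(\A)g\rangle=\int\frac{F(\theta)}{\theta(1-\theta)}\,m(dx).
\end{equation}
In particular,
\[
\|\Sv\|^2=\int\frac{dm}x,\qquad J(\Sv)=\int x\,dm,\qquad J(\W)=\int\frac x{1+x}\,dm .
\]
Moreover, for $0<r<1$,
\begin{equation}\label{eq:scpp}
J(\Sv+\sqrt r\Z)\ge\int\frac x{1+rx}\,dm,\qquad\text{and hence}\qquad \Delta\ge\frac12\int\log(1+x)\,dm .
\end{equation}
\end{prop}
\begin{IEEEproof}
See Appendix~\ref{app:spec}.
\end{IEEEproof}

For Gaussian $\Sv$, the measure $m$ is the distribution of the inverse eigenvalues of the covariance matrix, and \eqref{eq:scpp} holds with equality. Applying Jensen's inequality to \eqref{eq:scpp} in the variable $x/(1+x)$ recovers the usual SCPP.

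We next introduce a Lagrangian that interpolates between the two parts of Theorem~\ref{thm:epi}. Let $\kappa,\mu>0$, $t\in(0,1]$ and $\delta\ge0$. Put
\[
\Y:=\Sv+\sqrt t\Z+\X,\qquad P:=\|\X\|^2,\qquad K:=\|\Sv\|^2,\qquad\lambda:=1+\kappa,
\]
and
\begin{equation}\label{eq:Phi}
\Phi:=h_n(\Y)-h_n(\W)-\kappa\Delta-\frac\mu2(P+t-1)-\frac\delta2K .
\end{equation}
Let $\mathcal V_\delta(\kappa,\mu,t)$ be the supremum of $\Phi$ over independent $\Sv$ and $\X$ with $P$, $K$ and $h(\Sv)$ finite. The parameter $t$ is the amount of Gaussian noise that the added signal is forced to contain. Part (a) corresponds to $t=1$ and part (b) to $t\to0$. The term with $\delta$ serves only to ensure that a maximizer exists.

We have $h(\Y)\le h(\W+\X)$ and $I(\X;\X+\W)\le I(\X;\X+\Z)\le n\C(P)$. Therefore
\begin{equation}\label{eq:crude}
\Phi\le\C(P)-\kappa\Delta-\frac\mu2(P+t-1)-\frac\delta2K,\qquad\text{where }\Delta\ge0 .
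\end{equation}
Define two functions of $x>0$:
\begin{equation}\label{eq:jz}
\zeta:=\frac{\lambda x}{1+x},\qquad j:=x(1-\zeta)=\frac{x(1-\kappa x)}{1+x}.
\end{equation}

\begin{prop}[maximizers]\label{prop:max}
For $\delta>0$ the supremum $\mathcal V_\delta$ is attained. At maximizers, $P$, $K$ and $\Delta$ are bounded uniformly over compact sets of parameters with $\delta>0$. At every maximizer, $\Sv$ satisfies the hypotheses of Proposition~\ref{prop:spec}, and its measure $m$ satisfies
\begin{align}
J(\Y)&=\int j\,dm+\delta,\label{eq:m1}\\
\mu P+tJ(\Y)&=\int\zeta\,dm-\delta K,\label{eq:m2}\\
\int(\mu-j)(\zeta-t\mu)\,dm&\le\delta\,(1+2\kappa+\mu K).\label{eq:m3}
\end{align}
If $t=1$, then also
\begin{equation}\label{eq:m4}
\mu P\le\kappa\int x\,dm,\qquad \kappa\int x(\mu-j)\,dm\le\delta\,(1+2\kappa+2\delta+\mu+\mu K).
\end{equation}
\end{prop}
\begin{IEEEproof}
See Appendix~\ref{app:max}.
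\end{IEEEproof}

These relations involve only the scalar measure $m$, whatever the dimension. They do not force a maximizer to be Gaussian. They do limit how fast $\mathcal V_0$ can grow along suitable paths, and this will be enough.

\begin{prop}[comparison]\label{prop:compare}
Let $\tau\mapsto(\kappa,\mu,t)\in(0,\infty)^2\times(0,1]$ and $\tau\mapsto G\in\mathbb{R}$ be $C^1$ on $[\tau_0,\tau_1]$. Suppose there is $M>0$ such that, for all $\tau$, all $\delta\in(0,1]$ and every maximizer of $\Phi$,
\begin{equation}\label{eq:D}
D:=-\dot\kappa\Delta-\frac{\dot\mu}2(P+t-1)+\frac{\dot t}2\big(J(\Y)-\mu\big)\ \le\ \dot G+M\delta(1+K).
\end{equation}
Then the value of $\mathcal V_0-G$ at $\tau_1$ is at most its value at $\tau_0$.
\end{prop}
\begin{IEEEproof}
For small $\epsilon>0$ put $\delta(\tau)=\epsilon e^{2M(\tau-\tau_0)}\le1$, and let $\nu(\tau)$ be the value of $\mathcal V_{\delta(\tau)}$ on the path. For a fixed pair $(\Sv,\X)$, Proposition~\ref{prop:score} shows that $\Phi$ is differentiable along the path, with derivative $D-M\delta K$.

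The quantities $P,K,\Delta$ are uniformly bounded over all maximizers on the path, and $J(\Y)\le1/t$. Hence $\nu$ is a supremum of uniformly Lipschitz functions, and is Lipschitz. At an interior point where $\nu$ is differentiable, fix a maximizer. The function $\nu-\Phi$ has a minimum at that point, so
\[
\dot\nu=D-M\delta K\le\dot G+M\delta .
\]
Now integrate and let $\epsilon\to0$, using $\mathcal V_\delta\uparrow\mathcal V_0$ as $\delta\downarrow0$.
\end{IEEEproof}

The comparison function will be the value of a Gaussian stationary point. For $s>0$ and $y>s+1$, put
\begin{equation}\label{eq:gauss}
\begin{gathered}
w:=s+1,\qquad\mu:=\frac1y,\qquad\kappa:=s\Big(1-\frac wy\Big),\\
G(s,y):=\frac12\log\frac yw-\frac\kappa2\log\frac ws-\frac\mu2(y-w).
\end{gathered}
\end{equation}
With $\kappa$ and $\mu$ held fixed, both partial derivatives of the last expression vanish at $(s,y)$. Consequently, along any $C^1$ path of points $(s,y)$,
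\begin{equation}\label{eq:Gdot}
\dot G=-\frac{\dot\kappa}2\log\frac ws-\frac{\dot\mu}2(y-w).
\end{equation}

\begin{prop}[two scalar inequalities]\label{prop:scalar}
Let $\kappa,\mu$ be as in \eqref{eq:gauss}, and put $\ell:=s\log(1+1/s)$.
\begin{enumerate}
\item[(a)] If $y-w>s$, there is $C_1\ge0$, continuous in $(s,y)$, such that for all $x>0$
\[
\ell x-\log(1+x)\le C_1\,x(\mu-j).
\]
\item[(b)] If $y\ge5w$ and $t\in[0,1]$, there is $C_2\ge0$, continuous in $(s,y,t)$, such that for all $x>0$
\[
\Big(\frac y2+t\Big)(\mu-j)+\zeta-\frac{y-s}y\le C_2\,(\mu-j)(\zeta-t\mu).
\]
\end{enumerate}
\end{prop}
\begin{IEEEproof}
See Appendix~\ref{app:scalar}.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:epi}}\label{sec:proof}

\emph{Step 1: if $y\ge5w$, then $\mathcal V_0(\kappa,\mu,1)\le G(s,y)$.}

Put $\sigma:=(y-w)/w$. Then $\kappa=s\sigma/(1+\sigma)$ and
\begin{equation}\label{eq:level}
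2G=\log(1+\sigma)-\frac\sigma{1+\sigma}(1+\ell).
\end{equation}
The function $\ell(s)$ increases from $0$ to $1$. The right side of \eqref{eq:level} vanishes at $\sigma=0$, has $\sigma$-derivative $(\sigma-\ell)/(1+\sigma)^2$, and tends to infinity with $\sigma$.

Let $(s_1,y_1)$ be the given point and $G_1:=G(s_1,y_1)$. At this point $\sigma\ge4$, so $2G_1\ge\log5-8/5>0$. Hence for each $s\in(0,s_1]$ the equation $G=G_1$ has a unique positive solution $\sigma(s)$. It is smooth and increasing in $s$. We follow this level curve, with $s$ as the parameter and $t=1$.

Along the curve $\dot\kappa>0$, and \eqref{eq:Gdot} with $\dot G=0$ gives $-\dot\mu=\mu\ell\dot\kappa/\kappa$. Since $G_1>0$ and $(1+1/\sigma)\log(1+\sigma)\le1+\sigma/2$, we also have $\sigma>2\ell\ge2s/w$. Thus $y-w>s$, and Proposition~\ref{prop:scalar}(a) applies. At a maximizer, \eqref{eq:scpp} and the first part of \eqref{eq:m4} give
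\[
D=\dot\kappa\Big(\frac{\ell\mu P}{2\kappa}-\Delta\Big)
\le\frac{\dot\kappa}2\int\big(\ell x-\log(1+x)\big)\,dm
\le\frac{\dot\kappa\,C_1}2\int x(\mu-j)\,dm .
\]
By the second part of \eqref{eq:m4}, condition \eqref{eq:D} holds on every interval $[s_0,s_1]$ with $s_0>0$.

Let $\mu_0$ be the value of $\mu$ at $s_0$. Proposition~\ref{prop:compare} and \eqref{eq:crude} show that at the given point
\[
\mathcal V_0(\kappa,\mu,1)\le\max_{P\ge0}\Big\{\C(P)-\frac{\mu_0}2P\Big\}=\frac12\Big(\log\frac1{\mu_0}-1+\mu_0\Big).
\]
As $s_0\to0$ we have $\ell\to0$ and $w\to1$, so $\mu_0\to1/(1+\sigma(0^+))$. By \eqref{eq:level}, the right side tends to $G_1$. This proves Step 1.

For part (a) of the theorem, take $y=w+p\ge5w$. Step 1 and the hypotheses give
\[
h_n(\W+\X)-h_n(\W)\le G+\frac\kappa2\log\frac ws+\frac\mu2p=\frac12\log\frac yw ,
\]
which is \eqref{eq:back}.

\emph{Step 2: removing the forced noise.}

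Let $s_1$ and $p$ satisfy the hypothesis of part (b). Put $w_1=s_1+1$ and $y_1=s_1+p$, so that $y_1\ge7w_1$. Fix $\kappa=s_1(1-w_1/y_1)$. We use $y\in[y_1-2,y_1]$ as the parameter, with
\[
\mu=\frac1y,\qquad t=\frac{y_1-y}2 .
\]
On this interval $y\ge5+7s_1>5+\frac{25}4\kappa$. The map $s\mapsto s(1-(s+1)/y)$ has positive derivative on $[0,y/5-1]$. At the right endpoint it equals $\frac45(y/5-1)$, which exceeds $\kappa$. So there is a unique $s=s(y)$ in this range for which \eqref{eq:gauss} holds. It is smooth in $y$, it satisfies $y\ge5w$, and $s(y_1)=s_1$.

Let $G=G(s(y),y)$. At the starting point $y=y_1-2$ we have $t=1$, so $\mathcal V_0\le G$ there by Step 1.

Along the path, $\dot\kappa=0$, $\dot\mu=-1/y^2$, $\dot t=-1/2$ and $\dot G=(y-w)/(2y^2)$. At a maximizer, we use \eqref{eq:m2}, then \eqref{eq:m1}, and then Proposition~\ref{prop:scalar}(b):
\begin{align*}
2y\,(D-\dot G)&=\mu(P+t)-\frac{y-s}y+\frac y2\big(\mu-J(\Y)\big)\\
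&=\Big(\frac y2+t\Big)\big(\mu-J(\Y)\big)+\int\zeta\,dm-\delta K-\frac{y-s}y\\
&\le\int\Big[\Big(\frac y2+t\Big)(\mu-j)+\zeta-\frac{y-s}y\Big]dm\\
&\le C_2\int(\mu-j)(\zeta-t\mu)\,dm .
\end{align*}
By \eqref{eq:m3}, condition \eqref{eq:D} holds on every compact subinterval of $[y_1-2,y_1)$. Hence $\mathcal V_0(\kappa,1/y,t)\le G(s(y),y)$ for every $y$ in that range.

Now fix $\Sv$ and $\X$ as in the theorem. Use $h(\Sv+\X)\le h(\Y)$ and let $y\uparrow y_1$. This gives
\[
h_n(\Sv+\X)-h_n(\Sv)\le G(s_1,y_1)+\lambda\Delta+\frac{p-1}{2y_1}.
\]
Since $\Delta\le\frac12\log(w_1/s_1)$ and $p-1=y_1-w_1$, the right side is at most $\frac12\log(y_1/s_1)$. This is \eqref{eq:forw}. \hfill$\blacksquare$

\section{When Are the Power Conditions Needed}\label{sec:limits}

Theorem~\ref{thm:epi} is false without a lower bound on $p$, even for Gaussian vectors.

\begin{prop}
For $n=2$ and any $N,s>0$, both \eqref{eq:back} and \eqref{eq:forw} fail for all sufficiently small $p$.
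\end{prop}
\begin{IEEEproof}
Choose $s'<s<s''$ with $(1+N/s')(1+N/s'')=(1+N/s)^2$. Let $\Sv$ be Gaussian with covariance $\mathrm{diag}(s',s'')$, so that $\Delta_N(\Sv)=\C(N/s)$. Let $\X$ be Gaussian with covariance $\mathrm{diag}(2p,0)$.

Both sides of \eqref{eq:forw} vanish at $p=0$. There the left side has slope $1/(2s')$ and the right side has slope $1/(2s)$. For \eqref{eq:back} the slopes are $1/(2(s'+N))$ and $1/(2(s+N))$.
\end{IEEEproof}

This example is the time-sharing gain exploited by Costa's noiseberg scheme \cite{Noiseberg}. Our results do not cover the low-rate portions of the boundary where such a gain can appear. They also leave open the mixed channels in which $a^2b^2P_2$ is small. We do not claim that the constants $4$, $6$ and $7$ are the best possible.

Theorem~\ref{thm:cap} does not conflict with the counterexample in \cite{Wyd}, which concerns a channel with two weak cross links.

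\section{Conclusion}

We have determined the capacity region of the mixed G-IC under the explicit condition \eqref{eq:cond}. This settles the high-SNR regime for every pair of cross gains with $|ab|<1$. In that regime a single number, the area under the MMSE curve of user 1 between the two SNRs, limits the rate of user 2 at both receivers. No choice of codebooks then improves on Gaussian superposition coding.

\appendices

\section{Proof of Proposition~\ref{prop:ach}}\label{app:ach}

Let $X_1=U+U'$, where $U\sim\mathcal N(0,P_1-v)$, $U'\sim\mathcal N(0,v)$ and $X_2\sim\mathcal N(0,P_2)$ are independent. User 1 sends a common message of rate $R_c$ through $U$ and superimposes a private message of rate $R_p$. Receiver 1 decodes all three messages. Receiver 2 decodes its own message, and decodes the common message nonuniquely.

The standard joint-typicality analysis \cite[Ch.~6]{EK} achieves the closure of the set of rates satisfying
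\begin{gather*}
R_p<\C(v),\qquad R_c+R_p<\C(P_1),\qquad R_2<\C(b^2P_2),\\
R_p+R_2<\C(v+b^2P_2),\qquad R_c+R_p+R_2<\C(P_1+b^2P_2),\\
R_2<\C\Big(\frac{P_2}{1+a^2v}\Big),\qquad R_c+R_2<\C\Big(\frac{P_2+a^2(P_1-v)}{1+a^2v}\Big).
\end{gather*}
If $v=0$, the private message is omitted.

Given $(R_1,R_2)\in\R(v)$, take $R_p=\min\{R_1,\C(v)\}$ and $R_c=R_1-R_p$. We check the non-strict versions of these constraints. The third and fourth follow from \eqref{eq:r3}, because $\C(v)+\C(b^2P_2/(1+v))=\C(v+b^2P_2)$. The last follows from \eqref{eq:r4} if $R_c>0$, and from \eqref{eq:r2} if $R_c=0$. The others are immediate.

\section{Proof of Theorem~\ref{thm:cap}}\label{app:conv}

Consider a sequence of codes of rates $(R_1,R_2)$ with vanishing error probability, and let $\epsilon_n\to0$ be the normalized Fano term. Put
\[
N=a^{-2}-1,\qquad\Sv=\X_1+\Z_1,\qquad\W=\Sv+\sqrt N\Z .
\]
Then $\Y_1=\Sv+b\X_2$, and $\Y_2/a$ has the same joint law with $\X_2$ as $\W+\X_2/a$. Fano's inequality gives
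\begin{align}
R_1-\epsilon_n&\le\tfrac1nI(\X_1;\Y_1|\X_2)=h_n(\Sv)-h_n(\Z),\label{eq:f1}\\
R_2-\epsilon_n&\le\tfrac1nI(\X_2;\Y_2)=h_n(\W+\X_2/a)-h_n(\W).\label{eq:f2}
\end{align}
Since $|b|\ge1$, we have $I(\X_2;\Y_1|\X_1)\ge I(\X_2;\Y_2|\X_1)\ge I(\X_2;\Y_2)$. Also,
\[
I(\X_2;\Y_1)\ge I(\X_2;\Y_1|\X_1)-H(\X_1|\Y_1),\qquad H(\X_1|\Y_1)\le n\epsilon_n .
\]
Therefore
\begin{equation}\label{eq:f3}
R_2-2\epsilon_n\le h_n(\Sv+b\X_2)-h_n(\Sv).
\end{equation}

Define $v_n$ by $\Delta_N(\Sv)=\C(N/(1+v_n))$. Data processing gives $\Delta_N(\Sv)\le\C(N)$, and the entropy power inequality gives $\Delta_N(\Sv)\ge\C(N/(1+P_1))$. So $v_n\in[0,P_1]$. In what follows, all rate bounds hold up to an additive $3\epsilon_n$.

Three of the five bounds follow from the Gaussian maximum-entropy inequality:
\begin{itemize}
\item \eqref{eq:f1} gives \eqref{eq:r1};
\item the sum of \eqref{eq:f1} and \eqref{eq:f3} gives \eqref{eq:r5};
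\item the sum of \eqref{eq:f1} and \eqref{eq:f2} gives
\[
R_1+R_2\le\frac12\log\frac{1+a^2P_1+P_2}{a^2}-\Delta_N(\Sv),
\]
which is \eqref{eq:r4} with $v=v_n$.
\end{itemize}

Call $v\ge0$ \emph{admissible} if $a^2b^2P_2\ge7(1+a^2v)$. With $s=1+v$, this says $b^2P_2\ge7(s+N)$. Because $|ab|<1$, it also gives $P_2/a^2\ge4(s+N)$.

If $v\le v_n$, then $\Delta_N(\Sv)\le\C(N/s)$. So Theorem~\ref{thm:epi}(a) applies to \eqref{eq:f2} with $\X=\X_2/a$, and Theorem~\ref{thm:epi}(b) applies to \eqref{eq:f3} with $\X=b\X_2$. We conclude that
\begin{equation}\label{eq:adm}
\text{\eqref{eq:r2} and \eqref{eq:r3} hold for every admissible }v\le v_n .
\end{equation}

\emph{Part (i).} Define $v^\star$ by
\[
1+a^2v^\star=\frac{(1-a^2)(1+a^2P_1+P_2)}{1-a^2+(1-a^2b^2)P_2}.
\]
The right side of \eqref{eq:r4} is increasing in $v$, and at $v=0$ it is at most the right side of \eqref{eq:r5}. A direct computation shows that the two are equal at $v=v^\star$. In particular, $v^\star\ge0$.

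Condition \eqref{eq:cond} says that $\min\{P_1,v^\star\}$ is admissible, so $\hat v_n:=\min\{v_n,v^\star\}$ is admissible too. By \eqref{eq:adm}, the bounds \eqref{eq:r2} and \eqref{eq:r3} hold at $\hat v_n$. The bound \eqref{eq:r4} also holds at $\hat v_n$. If $\hat v_n=v_n$ this was shown above, and otherwise it coincides with \eqref{eq:r5}.

Passing to a subsequence along which $\hat v_n$ converges, we obtain $(R_1,R_2)\in\R$. Since $\R$ is closed, Proposition~\ref{prop:ach} completes the proof.

\emph{Part (ii).} The number $\bar v:=b^2P_2/7-a^{-2}$ is admissible, and $\bar v\ge b^2P_2/14$. If $v_n\ge\bar v$ for infinitely many $n$, then \eqref{eq:adm} gives
\[
R_2\le\C\Big(\frac{b^2P_2}{1+\bar v}\Big)<\C(14).
\]
Hence, if $R_2\ge\C(14)=\frac12\log15$, then $v_n$ is admissible for all large $n$. All five bounds then hold at $v_n$, and we conclude as in part (i).

\section{Proof of Proposition~\ref{prop:spec}}\label{app:spec}

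By Proposition~\ref{prop:score}, $\E[\Sv|\W]=\W-\rho_\W$ and $\E[\rho_\Sv|\W]=\rho_\W$. So $\E[g|\W]=\W$. Conditioning on $\Sv$ gives $\A g=\Sv$, and \eqref{eq:cyclic} follows.

Let $\varsigma$ be the spectral measure of $\A$ associated with $g$. It has no atom at either endpoint of $[0,1]$:
\begin{itemize}
\item If $\A\varphi=0$, then $\E[\varphi(\Sv)|\W]=0$. So the Gaussian convolution of $\varphi f_\Sv$ vanishes, which forces $\varphi=0$.
\item If $\A\varphi=\varphi$, then $\varphi(\Sv)$ is almost surely a function of $\W$. The pair $(\Sv,\W)$ has a positive density, so $\varphi$ is constant. Constants are orthogonal to the centered vector $g$.
\end{itemize}
Let $m$ be the image of $\theta(1-\theta)\,\varsigma(d\theta)$ under $\theta\mapsto x$. Its total mass is $\langle\A g,(1-\A)g\rangle=\langle\Sv,\rho_\Sv\rangle=1$. This proves \eqref{eq:spec}. The three stated formulas follow from \eqref{eq:cyclic} and from $J(\W)=\langle\rho_\Sv,\A\rho_\Sv\rangle$.

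For \eqref{eq:scpp}, let $\mathbf B$ be a Brownian motion independent of $\Sv$. Put $\Sv_r=\Sv+\mathbf B_r$ and $\W=\Sv_1$. Given a square-integrable $\varphi$, define
\[
\psi(\W)=\E[\varphi(\Sv)|\W],\qquad\mathbf M_r=\E[\psi(\W)\,|\,\Sv,\mathbf B_r].
\]
Then $\mathbf M_r$ is a function of $\Sv_r$. Also $\mathbf M_0=\A\varphi$ and $\|\mathbf M_1\|^2=\langle\varphi,\A\varphi\rangle$.

For almost every $u$, expand $\psi(u+\cdot)$ in Hermite polynomials, and let $\psi_{u,k}$ be its component of degree $k$. Then
\[
\E\big[|\mathbf M_r|^2\,\big|\,\Sv=u\big]=\sum_{k\ge0}r^k\,\E|\psi_{u,k}(\Z)|^2 .
\]
Since $r^k\le r$ for $k\ge1$, it follows that
\[
\|\mathbf M_r\|^2\le(1-r)\|\A\varphi\|^2+r\langle\varphi,\A\varphi\rangle .
\]
Moreover, $\langle\rho_{\Sv_r},\mathbf M_r\rangle=\langle\rho_\Sv,\mathbf M_r\rangle=\langle\rho_\Sv,\A\varphi\rangle$. Expanding $\|\rho_{\Sv_r}-\mathbf M_r\|^2\ge0$ now gives
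\[
J(\Sv_r)\ge2\langle\rho_\Sv,\A\varphi\rangle-\big\langle\varphi,\A\big(r+(1-r)\A\big)\varphi\big\rangle .
\]
Choose $\varphi=(r+(1-r)\A)^{-1}\rho_\Sv$. By \eqref{eq:cyclic} and \eqref{eq:spec}, the right side becomes
\[
\int\frac\theta{r+(1-r)\theta}\,x\,dm=\int\frac x{1+rx}\,dm .
\]
Finally, for every $\epsilon>0$,
\[
\Delta\ge h_n(\Sv_1)-h_n(\Sv_\epsilon)=\frac12\int_\epsilon^1J(\Sv_r)\,dr .
\]
Letting $\epsilon\to0$ gives the second inequality in \eqref{eq:scpp}.

\section{Proof of Proposition~\ref{prop:max}}\label{app:max}

\emph{Existence.} Taking $\Sv$ standard Gaussian and $\X=\mathbf 0$ gives a lower bound on $\mathcal V_\delta$ that is locally uniform in the parameters. By \eqref{eq:crude}, near-maximizers therefore have locally uniformly bounded $P$, $K$ and $\Delta$. Their entropy $h_n(\Sv)=h_n(\W)-\Delta$ is then bounded below.

Pass to a maximizing sequence that converges in law. By Proposition~\ref{prop:smooth}, $h(\Y)$ and $h(\W)$ converge. The moments $P$ and $K$ are lower semicontinuous. The entropy $h(\Sv)$ is upper semicontinuous. Indeed, up to a constant it equals $\E|\Sv|$, which converges, minus the relative entropy with respect to the density proportional to $e^{-|u|}$. The coefficient of $h_n(\Sv)$ in $\Phi$ is $\kappa>0$, so the limit is a maximizer.

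Entropies are invariant under translation, so $\Sv$ and $\X$ are centered at every maximizer.

\emph{Stationarity in $\Sv$.} We first show that $f_\Sv>0$ almost everywhere. Otherwise, mix $f_\Sv$ with weight $\epsilon$ with the uniform density on a bounded subset of $\{f_\Sv=0\}$. This has the following effects:
\begin{itemize}
\item $h(\Sv)$ increases by $\epsilon\log(1/\epsilon)+O(\epsilon)$;
\item $h(\Y)$ decreases by at most $O(\epsilon)$, by concavity;
\item $h(\W)$ increases by at most $O(\epsilon)$, since the new entropy is at most the new expectation of $V_\W$, which grows at most quadratically;
\item $K$ changes by $O(\epsilon)$.
\end{itemize}
So $\Phi$ would increase for small $\epsilon$, a contradiction.

Next replace $f_\Sv$ by $f_\Sv(1+\epsilon\chi)$, where $\chi$ is bounded and $\E\chi(\Sv)=0$. The densities of $\Y$ and $\W$ are multiplied by $1+\epsilon\E[\chi|\Y]$ and $1+\epsilon\E[\chi|\W]$, respectively. The derivative of $\Phi$ at $\epsilon=0$ vanishes for every such $\chi$. Hence, for almost every $u$,
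\[
\kappa V_\Sv(u)+\E V_\Y(u+\sqrt t\Z+\X)-\lambda\,\E V_\W(u+\Z)-\frac\delta2|u|^2=\text{const}.
\]
By Proposition~\ref{prop:smooth} and dominated convergence, the two expectations are $C^1$ in $u$, with gradients of at most linear growth. The same is then true of a version of $V_\Sv$, so Proposition~\ref{prop:spec} applies. Differentiating in $u$ gives
\begin{equation}\label{eq:EL}
\xi:=\E[\rho_\Y|\Sv]=\lambda\A\rho_\Sv-\kappa\rho_\Sv+\delta\Sv=F(\A)g,
\end{equation}
where
\[
F(\theta)=(\lambda\theta-\kappa)(1-\theta)+\delta\theta=(j+\delta)\theta .
\]

\emph{Stationarity in $\X$.} Put $\Y_\epsilon=\Y+\epsilon\X$. Then $h(\Y_\epsilon)$ equals $\E V_\Y(\Y_\epsilon)$ minus the relative entropy of $\Y_\epsilon$ with respect to $\Y$. By data processing, that relative entropy is at most $\epsilon^2nP/(2t)$. So the derivative of $h_n(\Y_\epsilon)$ at $\epsilon=0$ is $\langle\rho_\Y,\X\rangle$, and optimality gives
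\begin{equation}\label{eq:ELX}
\langle\rho_\Y,\X\rangle=\mu P .
\end{equation}

\emph{Proof of \eqref{eq:m1} and \eqref{eq:m2}.} From \eqref{eq:cyclic}, \eqref{eq:spec} and \eqref{eq:EL}, together with $j/x=1-\zeta$, we get
\[
\langle\xi,\rho_\Sv\rangle=\int j\,dm+\delta,\qquad
\langle\xi,\Sv\rangle=1-\int\zeta\,dm+\delta K,\qquad
\|\xi\|^2=\int\frac{(j+\delta)^2}x\,dm .
\]
Since $\rho_\Y=\E[\rho_\Sv|\Y]$, we have $J(\Y)=\langle\rho_\Y,\rho_\Sv\rangle=\langle\xi,\rho_\Sv\rangle$. This is \eqref{eq:m1}. Next,
\[
1=\langle\rho_\Y,\Y\rangle=\langle\xi,\Sv\rangle+tJ(\Y)+\mu P,
\]
which is \eqref{eq:m2}.

\emph{Proof of \eqref{eq:m3}.} The vectors $\xi$, $\Z$ and $\X$ are independent and centered. Using \eqref{eq:ELX},
\[
0\le\|\rho_\Y-\xi-\mu\sqrt t\Z-\mu\X\|^2=J(\Y)-\|\xi\|^2-2\mu tJ(\Y)+\mu^2t-\mu^2P .
\]
Since $1-\zeta\ge-\kappa$, we have $\|\xi\|^2\ge\int j(1-\zeta)\,dm-2\kappa\delta$. Eliminate $\mu P$ by \eqref{eq:m2}, and then $J(\Y)$ by \eqref{eq:m1}. This yields
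\[
0\le\int\big[j\zeta-\mu\zeta+t\mu(\mu-j)\big]\,dm+\delta(1+2\kappa+\mu K),
\]
which is \eqref{eq:m3}.

\emph{Proof of \eqref{eq:m4}.} Let $t=1$, so that $\Y=\W+\X$. Since $\zeta-j=\kappa x$, relations \eqref{eq:m1} and \eqref{eq:m2} give
\begin{equation}\label{eq:t1}
\mu P=\kappa\int x\,dm-\delta(1+K),\qquad
\kappa\int x\,dm=\int\zeta\,dm-J(\Y)+\delta\le\lambda+\delta .
\end{equation}
The first relation proves the first part of \eqref{eq:m4}.

Put $\eta=\E[\rho_\Y|\W]$, so that $\E[\eta|\Sv]=\xi$. For every square-integrable $\varphi$,
\[
0\le\big\|\eta-\E[\varphi(\Sv)|\W]\big\|^2=\|\eta\|^2-2\langle\xi,\varphi\rangle+\langle\varphi,\A\varphi\rangle .
\]
Take $\varphi=F_\epsilon(\A)g$ with $F_\epsilon(\theta)=(j+\delta)\mathbf 1\{\theta>\epsilon\}$, and let $\epsilon\to0$. By monotone convergence and then \eqref{eq:t1},
\[
\|\eta\|^2\ge\int(j+\delta)^2\,\frac{1+x}x\,dm\ge\int j(1-\kappa x)\,dm-2\delta(\kappa+\delta).
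\]
In particular, $\int x^2\,dm<\infty$. Since $\eta$ and $\X$ are independent and centered,
\[
0\le\|\rho_\Y-\eta-\mu\X\|^2=J(\Y)-\|\eta\|^2-\mu^2P .
\]
Substituting \eqref{eq:m1}, \eqref{eq:t1} and the bound on $\|\eta\|^2$ gives the second part of \eqref{eq:m4}.

\section{Proof of Proposition~\ref{prop:scalar}}\label{app:scalar}

\emph{Part (a).} Put $x_1=1/s$ and $x_2=1/(y-w)$, so that $x_2<x_1$. By \eqref{eq:jz} and \eqref{eq:gauss},
\[
\mu-j=\frac{\kappa(x-x_1)(x-x_2)}{1+x}.
\]
Let
\[
\phi(x)=\frac{(1+x)\log(1+x)}x=\int_0^1\frac{1+x}{1+rx}\,dr .
\]
Then $\phi(0)=1$ and $\phi'(x)=\int_0^1(1-r)(1+rx)^{-2}\,dr$. It follows that $\phi'''>0$ and
\[
\phi'(x_1)\le\int_0^1\frac{dr}{1+rx_1}=\ell .
\]
Define
\[
c_1=\frac{\ell-\phi'(x_1)}{x_1-x_2}\ge0,\qquad Q_1(x)=c_1(x-x_1)(x-x_2)+\phi(x)-\ell(1+x).
\]
Then $Q_1(x_1)=Q_1'(x_1)=0$, and so
\[
\frac{Q_1(x)}{(x-x_1)^2}=\int_0^1(1-r)\,Q_1''\big(x_1+r(x-x_1)\big)\,dr .
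\]
This is increasing in $x$, because $Q_1'''=\phi'''>0$. Since $Q_1(0)=c_1x_1x_2+1-\ell\ge0$, we get $Q_1\ge0$ on $[0,\infty)$. Multiplying by $x/(1+x)$ proves (a), with $C_1=c_1/\kappa$.

\emph{Part (b).} Put
\[
q=y-s,\qquad z=\frac qy,\qquad z'=\frac wy,\qquad c=\frac y2+t .
\]
Then $\lambda=qw/y$, $z+z'=1+\mu$ and $zz'=\mu\lambda$. Since $x=\zeta/(\lambda-\zeta)$, it follows that
\[
\mu-j=\frac{(\zeta-z)(\zeta-z')}{\lambda-\zeta},\qquad0<\zeta<\lambda .
\]
The right side of the claimed inequality minus its left side therefore equals $\frac{\zeta-z}{\lambda-\zeta}\,Q_2(\zeta)$, where
\[
Q_2(\zeta)=(\zeta-z')\big(C_2(\zeta-t\mu)-c\big)-(\lambda-\zeta).
\]
Choose
\[
C_2=\frac y{q-t}\Big(c+\frac{qs}{q-w}\Big)>0 .
\]
Since $z-z'=(q-w)/y$ and $\lambda-z=qs/y$, this choice gives $Q_2(z)=0$. Moreover,
\[
Q_2(0)=\frac{wq}{y(q-t)}\Big[2t+\frac{ts}{q-w}-\Big(\frac y2-s\Big)\Big].
\]
For $y\ge5w$ we have $q-w>3s$ and $y/2-s\ge5/2$. So the bracket is at most $2+\frac13-\frac52<0$.

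Thus $Q_2$ is a convex quadratic with $Q_2(0)<0=Q_2(z)$. It has the sign of $\zeta-z$ on $[0,\infty)$, which proves (b).

\end{document}
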